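\documentclass{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\Rbar}{\bar{R}}
\newcommand{\rb}{\bar{\rho}}
\newcommand{\ev}{\mathrm{ev}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Unique Decoding of Nonlinear AG Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Majority voting is extended to the nonlinear codes that Elkies obtained by evaluating rational functions of bounded degree. It decodes them up to half the designed distance on curves of any genus. Consequently, for every square $q\ge9$, there are $q$-ary codes that exceed the Tsfasman--Vl\u{a}du\c{t}--Zink bound by $\log_q(1+q^{-3})$ and are constructed, encoded, and decoded in deterministic polynomial time. The same vote, held at a moving point, recovers a squarefree polynomial from noisy values of its quadratic character up to half the distance given by Weil's bound.
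\end{abstract}

\section{Introduction}

Tsfasman, Vl\u{a}du\c{t}, and Zink \cite{tvz} showed that Goppa's codes over a field of square order $q$ attain the rate
\[
	1-\delta-\frac{1}{\sqrt q-1}
\]
at relative distance $\delta$. This TVZ bound is attained in polynomial time. The towers of Garcia and Stichtenoth supply explicit curves \cite{gs,shum}, and the majority voting of Feng and Rao \cite{fengrao} and Duursma \cite{duursma} decodes up to half the designed distance.

Nonlinear codes do better. Elkies \cite{elkies01} evaluated all rational functions of bounded degree, with $\infty$ as an extra letter, and Xing \cite{xing} then exceeded the TVZ bound over the original alphabet. The gain was raised to $\log_q(1+q^{-3})$ by Elkies \cite{elkies03}, with related constructions by Niederreiter and \"Ozbudak \cite{no04} and by Stichtenoth and Xing \cite{sx}. The last two are constructive to a large extent, but we know of no efficient decoder for any of these families. Elkies pointed out that the use of his codes depends on new computational problems on curves, which he solved in genus zero. The gain in dimension is much smaller than the genus, so a decoder that gives up half the genus in its radius loses far more than was gained.

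The aim of this paper is to solve the decoding problem and so to pass the TVZ bound in polynomial time. We start from the decoder of Lee, Bras-Amor\'os, and O'Sullivan \cite{lbo} for linear codes with an arbitrary divisor. It keeps a module of interpolating polynomials and lets their leading terms at a point $Q$ elect the next coefficient of the message. In Elkies's codes the message has unknown poles and no finite expansion in a fixed basis. We therefore elect the coefficients of its Laurent series at $Q$, and absorb the unknown denominator into the error locator. The rates we reach were already known to exist. What is new is that they are reached by codes with a polynomial-time decoder.

The vote also applies to a second nonlinear code, whose words list the quadratic characters of the values of a polynomial of degree at most $k$. Kopparty \cite{kopparty} recently gave the first polynomial-time decoder for it, for $k=o(\sqrt q)$ and a constant fraction of errors, which we recall as about $1/8$. We correct any number of errors below $(q-(2k-1)\sqrt q)/4$, which is half the designed distance. The interpolation conditions come from his work and from Stepanov's method \cite{stepanov}. The new step is to let $Q$ move and to find the points where the outcome of the vote changes.

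Section \ref{pre} states the voting principle and defines Elkies's codes. We follow \cite{stich} for function fields. Section \ref{dec} gives the decoder, Section \ref{asy} the codes beyond the TVZ bound, and Section \ref{chr} the decoder for characters. Examples and remarks close the paper.

\section{Preliminaries}\label{pre}

Let $S$ be a finite-dimensional vector space, filtered by a chain of subspaces running from $0$ to $S$, with successive quotients $S^\lambda$. A subspace $W$ inherits a filtration with quotients $W^\lambda\subset S^\lambda$. Call $\lambda$ a \emph{voter} if $\dim S^\lambda=1$. The following is an abstract form of the count behind \cite{fengrao,duursma,lbo}.

\begin{lem}\label{vote}
If $\dim W^\lambda\le1$ for all $\lambda$ and $2\dim W>\dim S$, then $W^\lambda=S^\lambda$ for more than half of the voters.
\end{lem}

\begin{IEEEproof}
The numbers $2\dim W^\lambda-\dim S^\lambda$ have a positive sum. Such a number is $1$ at a voter with $W^\lambda=S^\lambda$, is $-1$ at any other voter, and is at most $0$ elsewhere.
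\end{IEEEproof}

Let $X$ be a smooth, projective, geometrically irreducible curve of genus $g$ over $\F=\F_q$. Fix distinct rational points $P_1,\dots,P_n,Q$, put $D=\sum P_i$, and let $G$ be any divisor of degree $|G|\ge0$. For $f\in\F(X)$, let $B_f$ be the least effective divisor with $f\in\calL(G+B_f)$. The \emph{height} of $f$ is $\deg B_f$.

Choose functions $u_i$ with $v_{P_i}(u_i)=v_{P_i}(G)$, and put
\[
	f[i]=(u_if)(P_i)\in\F\cup\{\infty\}.
\]
Thus $f[i]=\infty$ exactly when $P_i\le B_f$. Write $\ev(f)=(f[1],\dots,f[n])$. For an integer $h\ge0$, define
\[
	C(G,h)=\{\ev(f)\mid \deg B_f\le h\},\quad d=n-|G|-2h.
\]
We assume $d\ge0$. For $h=0$ this is the linear code $C_\calL(D,G)$, and for $|G|=0$ it is the code of \cite{elkies01}, where the next proof is found.

\begin{prop}\label{dist}
If $f\ne f'$ have height at most $h$, then $\ev(f)$ and $\ev(f')$ differ in at least $d$ positions.
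\end{prop}

\begin{IEEEproof}
Suppose both words have $\infty$ in exactly $j$ common positions. Then $B=\max\{B_f,B_{f'}\}$ has degree at most $2h-j$. Let $Z$ be the sum of the $P_i$ where the words share a finite value. As $0\ne f-f'\in\calL(G+B-Z)$, we have $\deg Z+j\le|G|+2h$.
\end{IEEEproof}

As in \cite{lbo}, let
\[
	R=\bigcup_s\calL(sQ),\qquad \Rbar=\bigcup_s\calL(G+sQ).
\]
Fix a local parameter $t$ at $Q$, so that $\F(X)\subset\F((t))$. For a Laurent series $\psi$, put
\[
	\rho(\psi)=-v_Q(\psi),\qquad \rb(\psi)=-v_Q(\psi)-v_Q(G).
\]
The monomial $\varphi_s=t^{-s-v_Q(G)}$ has $\rb(\varphi_s)=s$, and $t^{-\lambda}\varphi_s=\varphi_{\lambda+s}$.

For a received word $v\in(\F\cup\{\infty\})^n$, the \emph{interpolation module} $I_v$ consists of the pairs $(a,b)\in R\oplus\Rbar$ such that
\[
	\begin{aligned}
	b[i]&=v_i\,a(P_i)&&\text{if }v_i\ne\infty,\\
	a(P_i)&=0&&\text{if }v_i=\infty.
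	\end{aligned}
\]

\section{Decoding Algorithm}\label{dec}

\subsection{Theory}

Let $f$ have height at most $h$. Let $E$ be the sum of the $P_i$ with $v_i\ne f[i]$, and let $e=\deg E$. Write $B_f=mQ+B'$ with $Q$ outside the support of $B'$. Then $0\le m\le h$, $\deg B'\le h-m$, and
\[
	f=\sum_{s\le m}\omega_s\varphi_s,\qquad\omega_s\in\F.
\]
Put $N=2n+3g$. Fix $s$ with $-(n+g)\le s\le m$, and suppose that
\[
	\psi=\sum_{s<j\le m}\omega_j\varphi_j
\]
is known. For $\lambda\le N$, define
\[
	S_\lambda=\{(a,b)\in I_v\mid\rho(a)\le\lambda,\ \rb(b-a\psi)\le\lambda+s\}.
\]
These spaces filter $S=S_N$. We embed $S^\lambda=S_\lambda/S_{\lambda-1}$ in $\F^2$ by taking the coefficient of $t^{-\lambda}$ in $a$ and the coefficient of $\varphi_{\lambda+s}$ in $b-a\psi$. We say that $\lambda$ \emph{votes for} $w$ if $S^\lambda=\F\cdot(1,w)$.

\begin{lem}\label{upper}
We have $\dim S\le 2(N+1-g)+s+|G|-n$.
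\end{lem}

\begin{IEEEproof}
Let $D_\infty$ be the sum of the $P_i$ with $v_i=\infty$. The map $(a,b)\mapsto a$ sends $S$ into $\calL(NQ-D_\infty)$, and its kernel is
\[
	\calL(G+(N+s)Q-D+D_\infty).
\]
Both divisors have degree at least $2g$. Add the two dimensions given by the Riemann--Roch theorem.
\end{IEEEproof}

\begin{lem}\label{lower}
The space
\[
	W=\{(a,af)\mid a\in\calL(NQ-B'-E)\}
\]
lies in $S$, has dimension at least $N+1-g-(h-m)-e$, and satisfies $W^\lambda\subset\F\cdot(1,\omega_s)$ for every $\lambda$.
\end{lem}

\begin{IEEEproof}
Since $a$ vanishes on $B'$, we have $af\in\Rbar$. At an error position, the order of $a$ exceeds the multiplicity of $P_i$ in $B'$, so $a(P_i)=(af)[i]=0$. At a correct position with $v_i$ finite, $(af)[i]=v_ia(P_i)$. At a correct position with $v_i=\infty$, we have $P_i\le B'$ and hence $a(P_i)=0$. Thus $(a,af)\in I_v$.

Next, $af-a\psi=a(\omega_s\varphi_s+\omega_{s-1}\varphi_{s-1}+\cdots)$. So $(a,af)\in S_\lambda$ whenever $\rho(a)\le\lambda\le N$, and its image in $\F^2$ is a multiple of $(1,\omega_s)$. The dimension bound is Riemann's inequality.
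\end{IEEEproof}

\begin{prop}\label{elect}
If $d-2e+2m-s>0$, then more than half of the voters vote for $\omega_s$.
\end{prop}

\begin{IEEEproof}
By Lemmas \ref{upper} and \ref{lower},
\[
	2\dim W-\dim S\ge d-2e+2m-s.
\]
Apply Lemma \ref{vote}.
\end{IEEEproof}

The genus has cancelled. Moreover the margin grows as $s$ decreases, so the vote can be continued until the series determines $f$.

\begin{prop}\label{pade}
Suppose $\rb(f-\psi)\le-(n+g+1)$. There is a nonzero pair $(a,b)\in\calL((h+g)Q)\oplus\Rbar$ with
\begin{equation}\label{rec}
	\rb(b-a\psi)\le h-n-1,
\end{equation}
and every such pair has $a\ne0$ and $f=b/a$.
\end{prop}

\begin{IEEEproof}
For existence, take a nonzero $a\in\calL((h+g)Q-B')$ and $b=af$. For any such pair, $\rb(b-af)\le h-n-1$, and so
\[
	b-af\in\calL(G+B'+(h-n-1)Q).
\]
This divisor has degree at most $-d-1<0$. Hence $b=af$, which also forces $a\ne0$.
\end{IEEEproof}

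\subsection{Algorithm}

The input is $v$. The following steps are run for each $m=0,1,\dots,h$.

\paragraph{Initialization} Set $\psi=0$.

\paragraph{Voting} For $s$ decreasing from $m$ to $-(n+g)$, compute the spaces $S^\lambda$. If some $w$ receives more than half of the votes, replace $\psi$ by $\psi+w\varphi_s$. Otherwise abandon this run.

\paragraph{Output} Find a pair as in Proposition \ref{pade} with $a\ne0$, abandoning the run if there is none. Output $b/a$ if its height is at most $h$ and $\ev(b/a)$ is at distance less than $d/2$ from $v$.

\begin{thm}\label{main}
If $2e<d$, the algorithm outputs $f$ and no other function. If $Q$ is also used as an evaluation point, one additional run decodes the resulting code of length $n+1$ up to half its designed distance $d+1$.
\end{thm}

\begin{IEEEproof}
In the run with the correct $m$, we have $2m-s\ge0$ throughout. Induction with Proposition \ref{elect} shows that every elected value is $\omega_s$, and Proposition \ref{pade} then gives $f$. Proposition \ref{dist} excludes any other output.

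Now let $Q$ be evaluated too, with the factor $t^{v_Q(G)}$. The last letter is $\omega_0$ if $m=0$, and $\infty$ otherwise. Let $e$ still count the errors in the first $n$ positions, and suppose the total number of errors is at most $d/2$.

If the last letter is wrong, then $d-2e\ge2$. If $m\ge1$, then $2m-s\ge1$. In either case Proposition \ref{elect} applies at every step. In the remaining case $m=0$ and $\omega_0=v_{n+1}$. The additional run starts from $\psi=v_{n+1}\varphi_0$ and $s=-1$, where Proposition \ref{elect} again applies. The output test is made with all $n+1$ positions.
\end{IEEEproof}

The second statement covers the codes of \cite{elkies01}, which use every rational point.

\subsection{Complexity}

Let the curve be given by a plane equation. We use the following standard fact \cite{hess,diem}. Divisors of functions, bases of Riemann--Roch spaces, and Laurent coefficients at rational points are computable in deterministic polynomial time. The time is measured in $q$, the sizes of the equation and the functions, the precision, and the degrees of the positive and negative parts of the divisors.

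We precompute bases of $\calL(NQ)$ and $\calL(G+(N+h)Q)$, their values at the $P_i$, and their expansions at $Q$ to order $O(n+g)$.

\begin{prop}\label{cost}
One run, apart from the final test, takes $O((n+g)^4)$ operations in $\F$. The whole algorithm runs in polynomial time.
\end{prop}

\begin{IEEEproof}
Since $\rb(\psi)\le h$, all pairs $(a,b)$ considered lie in the two precomputed spaces. The space $S$ and the solutions of \eqref{rec} are cut out by $O(n+g)$ linear equations. A nonzero element of $S$ has $\rho(a)\ge0$, or else $a=0$ and $\rb(b)\ge-|G|$. Hence $S_\lambda=0$ for $\lambda<-n$. List the two coefficients attached to each $\lambda$ in decreasing order of $\lambda$. One echelon form then displays all the $S^\lambda$. A run consists of $O(n+g)$ such eliminations, and there are at most $h+2$ runs.
\end{IEEEproof}

\section{Codes beyond the TVZ Bound}\label{asy}

Let $q=\ell^2\ge9$ be fixed and put $\gamma=1/(\ell-1)$. The tower of \cite{gs} gives curves with $n+1$ rational points, where $n\to\infty$ and $g/n\to\gamma$. Each is an extension of $\F(x)$ of degree $O(n)$, defined by $O(\log n)$ explicit equations. A primitive element yields a plane equation of polynomial size, so the previous section applies. See also \cite{shum}.

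Since $n\ge g$ for large $n$, we can start from $A=0$ and add points $P_i$ one at a time, keeping $\dim\calL(A)=1$, until $\deg A=g$ \cite[Proposition 1.6.12 and its proof]{stich}. Then $A$ is nonspecial, and so is $G=A+jQ$ for $j\ge0$. Hence $\dim\calL(G)=j+1$, and for each $i$ and each $k\ge1$ we can choose
\[
	\theta_{i,k}\in\calL(G+kP_i)\setminus\calL(G+(k-1)P_i).
\]
For integers $1\le p\le h$, let $\mathcal M$ be the set of functions
\begin{equation}\label{msg}
	f=f_0+\sum_{i\in T}\sum_{k=1}^{k_i}c_{i,k}\theta_{i,k},
\end{equation}
where $f_0\in\calL(G)$, $|T|=p$, $k_i\ge1$, $\sum k_i=h$, and $c_{i,k_i}\ne0$. Such an $f$ has $B_f=\sum_{i\in T}k_iP_i$, and its representation \eqref{msg} is unique. Therefore
\begin{equation}\label{size}
	|\mathcal M|=q^{j+1}\binom np\binom{h-1}{p-1}(q-1)^pq^{h-p}.
\end{equation}
Placing the poles on $D$ in this way, and overwriting them to return to $q$ letters, is the idea of Stichtenoth and Xing \cite{sx}.

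\begin{thm}\label{tvz}
In each of the following cases there are codes $C$ of length $n\to\infty$ and distance at least $\delta n$. They are constructed, encoded, and decoded from any fewer than $\delta n/2$ errors in deterministic time polynomial in $n$.
\begin{itemize}
\item[(a)] If $0<\delta<1-\gamma-5q^{-3}$, the codes have $q$ letters and
\[
	\tfrac1n\log_q|C|\ge1-\delta-\gamma+\log_q(1+q^{-3})-o(1).
\]
\item[(b)] If $0<\delta<1-\gamma-2q/(q^2-1)$, the codes have $q+1$ letters and
\[
	\tfrac1n\log_q|C|\ge1-\delta-\gamma+\log_q(1+q^{-1})-o(1).
\]
\end{itemize}
\end{thm}

\begin{IEEEproof}
Let $\kappa=3$ in (a) and $\kappa=1$ in (b). Put
\[
	\begin{aligned}
	p&=\lfloor n/(q^\kappa+1)\rfloor,& h&=\lceil qp/(q-1)\rceil,\\
	d&=\lceil\delta n\rceil+(\kappa-1)p,& j&=n-g-2h-d.
	\end{aligned}
\]
Then
\[
	\frac jn\to1-\gamma-\delta-\frac{2q/(q-1)+\kappa-1}{q^\kappa+1},
\]
which is positive by the hypothesis on $\delta$. So $G=A+jQ$ is defined for large $n$, and $d=n-|G|-2h$.

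In (b), take $C=\ev(\mathcal M)$. Proposition \ref{dist} gives the distance and Theorem \ref{main} the decoder.

In (a), replace each $\infty$ in $\ev(f)$ by $0$. This changes $p$ letters of every word, so the distance is at least $d-2p=\lceil\delta n\rceil$. A received word with $e<\delta n/2$ errors differs from $\ev(f)$ in at most $e+p<d/2$ positions. Theorem \ref{main} again recovers $f$. In both cases only the run $m=0$ is needed.

By Stirling's formula,
\[
	\begin{aligned}
	\binom{h-1}{p-1}&=q^{h+o(n)}(q-1)^{-p},\\
	\binom np&=q^{\kappa p+o(n)}(1+q^{-\kappa})^n.
	\end{aligned}
\]
As $j+2h+(\kappa-1)p=n-g-\lceil\delta n\rceil$, equation \eqref{size} becomes
\[
	|C|=q^{n-g-\delta n+o(n)}(1+q^{-\kappa})^n.
\]

Finally, the subset $T$ and the composition $(k_i)$ can be indexed by integers in polynomial time \cite{cover}. This gives the encoder. Once $f$ is known, linear algebra recovers the data in \eqref{msg}, and hence the message.
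\end{IEEEproof}

\section{Quadratic Character Codes}\label{chr}

In this section $q$ is odd, and the notation of the previous two sections is released. Let $\chi(\alpha)=\alpha^{(q-1)/2}$. A message is a squarefree $f\in\F[x]$ of degree at most $k$, whose leading coefficient is $1$ or a fixed nonsquare. Its codeword is $c=(\chi(f(\alpha)))_{\alpha\in\F}$. Assume $k\ge1$ and
\[
	d=\tfrac12\bigl(q-(2k-1)\sqrt q\bigr)>0.
\]

Distinct codewords differ in at least $d$ positions. This is clear for proportional messages. Otherwise let $z_0=\deg\gcd(f,f')$. Then $ff'$ has at most $2k-z_0$ distinct roots, and Weil's bound \cite[Theorem 5.41]{ln} gives $\sum_\alpha\chi(ff'(\alpha))\le(2k-z_0-1)\sqrt q$, with $\chi$ read as an integer. At most $z_0$ positions are common zeros, and the claim follows.

\subsection{Theory}

Suppose $v\in\F^q$ differs from $c$ in $e<d/2$ positions, and $r=\deg f\ge4$. Put
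\[
	\begin{gathered}
	M=\lfloor\sqrt q\rfloor,\quad A=\tfrac{q-1}2,\quad B=M+1-\lceil r/2\rceil,\\
	N=Bq+(r-1)\tfrac{q+1}2.
	\end{gathered}
\]
Note that $M\ge2r-1$ and $N\ge Mq$.

Let $t=y-x$ and $\mathcal A=\F[x,y]/(t^M)$. For $U\in\mathcal A$, the polynomial $\bar U=U(x,x^q)$ is defined modulo $(x^q-x)^M$. With a new variable $z$, put
\[
	U^*=(1-xz)^{B-1+r/2}\,U\Bigl(x,\frac x{1-xz}\Bigr)\bmod z^M.
\]
Square roots of series with constant term $1$ are always taken with constant term $1$. Let $\calU$ be the space of $U\in\mathcal A$ with $\deg_xU^*\le A+B+r-2$.

The interpolation space $S$ consists of the $F\in\F[x]$ of degree less than $N$ for which some $U\in\calU$ satisfies
\begin{equation}\label{cong}
	F\equiv v_\alpha\bar U\pmod{(x-\alpha)^M}\quad\text{for all }\alpha\in\F.
\end{equation}

\begin{lem}\label{cupper}
We have $\dim S\le M(A+B+r-M)+N-Mq$.
\end{lem}

\begin{IEEEproof}
The substitution sends $t$ to $x^2z/(1-xz)$. So if the lowest term in $t$ of $U\in\calU$ is $U_j(x)t^j$, then the lowest term in $z$ of $U^*$ is $x^{2j}U_jz^j$. This leaves at most $A+B+r-1-2j$ dimensions for $U_j$, a positive number for $j<M$. Summing gives $\dim\calU\le M(A+B+r-M)$. Finally, $U$ determines $F$ modulo a polynomial of degree $Mq$.
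\end{IEEEproof}

\begin{lem}\label{clower}
There is a subspace $W\subset S$ with
\[
	\dim W\ge AB-r(M-1)^2/4-eM,
\]
whose elements are $F=E(x,x^q)f^{(q+1)/2}$ with $\deg_xE<A$ and $\deg_yE<B$.
\end{lem}

\begin{IEEEproof}
The map $E\mapsto F$ is injective because $A<q$, and $\deg F<N$. Put
\[
	\sigma=f(x)\bigl(f(y)/f(x)\bigr)^{1/2}\in\F[x,1/f][[t]]
\]
and $U=E\sigma\bmod t^M$.

We first count the conditions for $U$ to lie in $\mathcal A$, which may be done over $\bar\F$. Let $\beta$ be a root of $f$, put $u=x-\beta$, and let $\mathcal O=\bar\F[[u]][t]/(t^M)$. Then $\sigma$ is $u(1+t/u)^{1/2}$ times a unit of $\mathcal O$. Multiplication by $u(1+t/u)^{1/2}$ raises the total degree in $u,t$ by one. The part of $\mathcal O$ of degree $i$ has dimension at most $i+1$. The polar terms of degree $i+1$ are the $u^{i+1-j}t^j$ with $i+1<j<M$. So regularity at $\beta$ imposes at most
\[
	\sum_{i=0}^{M-3}\min\{i+1,M-i-2\}\le(M-1)^2/4
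\]
linear conditions. Impose them at all $r$ roots.

Then $U\in\calU$. Indeed, with $y=x/(1-xz)$, the polynomials $\tilde E=(1-xz)^{B-1}E(x,y)$ and $\tilde f=(1-xz)^rf(y)$ have degrees at most $A+B-2$ and $r$ in $x$. Also
\[
	U^*\equiv\tilde E\,f(x)\bigl(\tilde f/f(x)\bigr)^{1/2}\pmod{z^M}.
\]
The coefficients of the last factor, as a series in $z$, are rational functions of degree at most $0$.

If $f(\alpha)\ne0$, then in $\F[[x-\alpha]]$ the substitution $y=x^q$ turns $\sigma$ into $f\cdot(f^{q-1})^{1/2}=c_\alpha f^{(q+1)/2}$. Hence $F\equiv c_\alpha\bar U$ modulo $(x-\alpha)^M$. If $f(\alpha)=0$, the same congruence holds because $(q+1)/2\ge M$. At each error position, impose the $M$ conditions $\bar U\equiv0$ modulo $(x-\alpha)^M$. Then \eqref{cong} holds.
\end{IEEEproof}

\begin{lem}\label{cmargin}
We have $2\dim W>\dim S$.
\end{lem}

\begin{IEEEproof}
Lemmas \ref{cupper} and \ref{clower}, with $B\le M+1-r/2$, give
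\[
	\begin{split}
	2(2\dim W-\dim S)\ge{}&M(q-4e)-(r-1)q-rM^2\\
	&+(r-3)M-(r+1).
	\end{split}
\]
The second line is positive since $r\ge4$ and $M\ge2r-1$. Next,
\[
	\begin{split}
	&(r-1)q+rM^2-(2r-1)M\sqrt q\\
	&\qquad=(\sqrt q-M)\bigl((r-1)\sqrt q-rM\bigr)\le0,
	\end{split}
\]
because $(r-1)(M+1)<rM$. So the first line is at least $M(q-4e-(2r-1)\sqrt q)>0$.
\end{IEEEproof}

For $\beta\in\bar\F$, filter $S\otimes\bar\F$ by the order of vanishing at $\beta$. The voters are the orders $\lambda$ that occur. We say that $\lambda$ votes for a \emph{root} if $\lambda\bmod q\ge(q+1)/2$.

\begin{prop}\label{root}
More than half of the voters at $\beta$ vote for a root if and only if $f(\beta)=0$.
\end{prop}

\begin{IEEEproof}
Write $E=\sum_jE_j(x)(y-\beta^q)^j$. Then
\[
	E(x,x^q)=\sum_jE_j(x)(x-\beta)^{qj},
\]
whose order at $\beta$, if $E\ne0$, is congruent modulo $q$ to one of $0,\dots,A-1$. The factor $f^{(q+1)/2}$ adds $(q+1)/2$ if $f(\beta)=0$, and nothing otherwise. So every order occurring in $W\otimes\bar\F$ votes correctly. Apply Lemmas \ref{vote} and \ref{cmargin}.
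\end{IEEEproof}

There are too many $\beta$ to try, so we narrow them down with a Wronskian, as in the theory of Weierstrass points \cite{sv}. Let $H(x)$ be the matrix whose rows list the Hasse derivatives, of orders $0,\dots,N-1$, of a basis of $S$. The voters at $\beta$ are the pivot columns of $H(\beta)$. Let $\Delta\ne0$ be the minor of $H(x)$ on its pivot columns over $\F(x)$. Its degree is at most $N^2$.

\begin{prop}\label{wr}
The polynomial $f$ divides $\Delta$.
\end{prop}

\begin{IEEEproof}
Suppose $\Delta(\beta)\ne0$. Specialization cannot raise the rank of the first $l$ columns, and the generic pivot columns remain independent at $\beta$. So $H(\beta)$ has the generic pivot columns. Thus the vote has the same outcome at all such $\beta$. Infinitely many of them are not roots of $f$, so by Proposition \ref{root} none is.
\end{IEEEproof}

\subsection{Algorithm}

Test all messages of degree at most $3$ directly. Then do the following for each $r=4,\dots,k$.

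\paragraph{Interpolation} Compute $S$ and $\Delta$, skipping this $r$ if $S=0$. Factor $\Delta$ over $\F$.

\paragraph{Voting} For each monic irreducible factor $\pi$, hold the vote at the class of $x$ in $\F[x]/(\pi)$. Keep $\pi$ if a root is elected.

\paragraph{Output} Multiply the factors kept, and try both leading coefficients. Output the result if its degree is at most $k$ and its codeword is at distance less than $d/2$ from $v$.

\begin{thm}\label{char}
If $e<(q-(2k-1)\sqrt q)/4$, the algorithm outputs $f$ and no other message. It is deterministic and runs in time polynomial in $q$.
\end{thm}

\begin{IEEEproof}
For $r=\deg f\ge4$, Propositions \ref{root} and \ref{wr} show that the factors kept are exactly those of $f$. The distance bound excludes other outputs. All matrices, degrees, and extension degrees are polynomial in $q$. Berlekamp's algorithm \cite[Chapter 4]{ln} factors $\Delta$ deterministically in time polynomial in $q$ and $\deg\Delta$.
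\end{IEEEproof}

\section{Examples}

The figures below are evaluations of the formulas above. The algorithms have not been implemented.

\subsection{An Elkies Code on a Hermitian Curve}

The Hermitian curve over $\F_9$ has genus $3$ and $28$ rational points. The functions of degree at most $6$ give a code of length $28$ on ten letters, with designed distance $16$. Theorem \ref{main} corrects $7$ errors. Here $n=27$ and $N=63$. Suppose all seven errors avoid $Q$ and $m=0$. The first vote of the additional run has $\dim S\le94$ and $\dim W\ge48$, so it is won.

\subsection{Comparison with the Gilbert--Varshamov Bound}

For $q=49$, the gains in Theorem \ref{tvz} are about $2.2\cdot10^{-6}$ in (a) and $5.2\cdot10^{-3}$ in (b). Regard a code of (b) as a code on $L\ge q+1$ letters. Maximizing over $\delta$, at $\delta=(L-1)/(q+L-1)$, shows that it exceeds the Gilbert--Varshamov bound when
\[
	\Bigl(1+\frac1q\Bigr)\Bigl(1+\frac{q-1}L\Bigr)>q^\gamma.
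\]
For a code on the TVZ bound the first factor is absent. The largest $L$ reached in each way is as follows.
\[
	\begin{array}{c|ccc}
	q&49&64&81\\\hline
	\text{TVZ}&52&77&109\\
	\text{Theorem \ref{tvz}(b)}&54&80&112
	\end{array}
\]

\subsection{Legendre Symbols}

Let $q=10007$ and $k=10$. Theorem \ref{char} corrects $2026$ errors. For $r=10$, the estimates in the proofs give $\dim S\le505908$ and $\dim W\ge253186$.

The radius is close to optimal in general. Let $q=\ell^2$ with $2k\mid\ell+1$. The curve $y^2=x^{2k}+1$ is a quotient of the Hermitian curve and is therefore maximal. Split $x^{2k}+1$ into two factors of degree $k$. Their codewords are at distance $d+k+(\ell+1)/2$.

\section{Remarks}

Theorem \ref{tvz} makes the bounds of \cite{elkies01,elkies03,sx} algorithmic in the stated ranges of $\delta$. It does not improve them as existence results. Near the points where the TVZ and Gilbert--Varshamov bounds cross, averaging over divisors gives better codes \cite{no07}, and we do not know how to find those in polynomial time.

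We recompute each vote from scratch. The Gr\"obner basis updates of \cite{lbo} should lower the exponent in Proposition \ref{cost}. It also seems likely that interpolation with multiplicities \cite{gursud} can be adapted to list decode $C(G,h)$. For the character codes, polynomial-time list decoding from a fraction of errors above $1/4$ remains open.

\end{document}
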